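\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{proof}{{\it Proof:\/}}{$\Box$\vskip 0.08in}

\begin{document}

\begin{center}
{\LARGE\bf Unique product groups that are not diffuse}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{20pt}
\centerline{Abstract}
{\footnotesize
Every diffuse group has the unique product property, and it has been an open
question whether the converse holds. We show that it does not. The
counterexamples are torsion free hyperbolic groups with complete
presentations, in the sense of D\c{a}bkowski, Przytycki and Togha, read off
finite graphs of large girth. Their unique product property follows from a
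criterion for actions on CAT$(-1)$ spaces which applies slightly below
Bowditch's bound $2\log(1+\sqrt2)$ on translation lengths. The same groups show
that, for diffuseness of groups acting on such spaces, this bound is sharp.\par}

\vspace{20pt}

We compare two weakenings of left-orderability that arose in the study of
Kaplansky's problems on group rings, and we prove that they are different.
After recalling the definitions we state the main theorem, which lists the
groups separating the two properties. We then show that their relators block
every choice of signs for the generators, and that they rule out diffuseness
as well as left-orderability. The Main Lemma (Lemma \ref{main}) gives a
geometric condition for unique products which does not force diffuseness. We
check this condition on a complex built from regular hyperbolic squares. Some
consequences and open problems close the paper.

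\begin{definition}\label{def}
\begin{enumerate}
\item[(i)] A group $G$ has the \textup{unique product property} if for all
nonempty finite sets $A,B\subset G$ some element of $G$ can be written in
exactly one way as $ab$ with $a\in A$ and $b\in B$.
\item[(ii)] An element $c$ of a set $C\subset G$ is \textup{extreme} if there is
no $g\neq1$ for which both $gc$ and $g^{-1}c$ lie in $C$. The group $G$ is
\textup{diffuse} if each of its nonempty finite subsets has an extreme element.
\end{enumerate}
\end{definition}

Diffuse groups were introduced by Bowditch \cite{Bo}\footnote{Bowditch calls
the condition in (ii) weak diffuseness. Linnell and Witte Morris \cite{L-M}
proved that it is equivalent to his diffuseness, and also to the existence of a
locally invariant order in the sense of \cite{Ch}.}. A left-orderable group is
diffuse. A diffuse group has unique products, because an extreme element of
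$AB$ is a unique product. Dunfield showed that the first implication cannot be
reversed \cite[Appendix]{K-R}. Whether the second can be reversed is a question
going back to Bowditch's paper; see \cite{L-M,K-R}. We answer it in the
negative.

\begin{theorem}\label{thm}
Let $\sigma$ and $\tau$ be permutations of a finite set $I$, and let $i_0\in I$.
Let $\Theta$ be the graph with vertex set $I$ in which every $i$ is joined by
one edge to $\sigma(i)$ and by another to $\tau(i)$. Assume that $\Theta$ is
connected and has girth at least $72$. Then
$$G_\Theta=\langle\, a_i\ (i\in I)\ \mid\ a_{i_0}=1,\ \
a_{\sigma(i)}a_i^{-1}a_{\tau(i)}a_i^{-1}=1\ (i\in I)\,\rangle$$
is an infinite torsion free hyperbolic group, and:
\begin{enumerate}
\item[(a)] $G_\Theta$ has the unique product property;
\item[(b)] $G_\Theta$ is not diffuse, and neither is any of its nontrivial
quotients.
\end{enumerate}
\end{theorem}

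Such graphs exist because free groups are residually finite. Take for $I$ a
finite quotient of the free group on $\sigma,\tau$ in which no nonempty reduced
word of length less than $72$ is trivial, and let $\sigma,\tau$ act by
multiplication.

The first torsion free groups without unique products were constructed, also
from labelled graphs, by Rips and Segev \cite{R-S}. Promislow \cite{Pr} showed
that the Hantzsche--Wendt group is another example, and Gardam \cite{Ga} later
found nontrivial units in its group ring. Kionke and Raimbault \cite{K-R}
obtained further non-diffuse groups, among them the group of the Weeks manifold,
but left open whether any of these has unique products. In the other direction,
Delzant \cite{De} proved the unique product property for groups acting on
hyperbolic spaces with large translation lengths. Bowditch \cite{Bo} proved
that the group of a hyperbolic manifold is diffuse if its injectivity radius
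exceeds $\log(1+\sqrt2)$. These geometric criteria produce extreme elements
(compare \cite{Ch}), so they cannot separate the two properties. Our Main Lemma
starts, as they do, from a longest product. When that product fails to be
unique, we pass to a second one, which may be slightly shorter.

The algebraic side of the construction resembles an argument of D\c{a}bkowski, Przytycki and
Togha \cite{DPT}. In their terminology, a nonempty reduced word in generators
$x_i$ \emph{blocks} a choice of signs $\epsilon_i=\pm1$ if it, or its inverse,
is a product of the letters $x_i^{\epsilon_i}$. A presentation is
\emph{complete} if every choice of signs is blocked by a relator, and a
nontrivial group with a complete presentation is not left-orderable. In our groups
every choice of signs is blocked by a long cycle of $\Theta$.\footnote{
Relators of the shape used in Theorem \ref{thm} occur in Wada's presentation
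\cite{Wa} of the group of the double branched cover of a link. Greene \cite{Gr}
applied a maximum argument to them to prove non-left-orderability for
alternating links. The proof of Proposition \ref{complete}(b) is the same
argument, with an extreme element in place of a maximal one.}

Put $x_i=a_{\sigma(i)}a_i^{-1}$. The $i$-th relation of $G_\Theta$ then says
that $a_i$ is the middle term of a progression:
\begin{equation}\label{prog}
a_{\sigma(i)}=x_ia_i,\qquad a_{\tau(i)}=x_i^{-1}a_i .
\end{equation}
Label the step from $i$ to $\sigma(i)$ by $x_i$, the step from $i$ to $\tau(i)$
by $x_i^{-1}$, and the reverse steps by the inverse letters. The label of a path
in $\Theta$ is written from right to left.

\begin{proposition}\label{complete}
\begin{enumerate}
\item[(a)] The generators $x_i$ $(i\in I)$, with the labels of the embedded
cycles of $\Theta$ as relators, form a complete presentation of $G_\Theta$.
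\item[(b)] Every homomorphism from $G_\Theta$ to a diffuse group is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By (\ref{prog}), the label of a path from $j$ to $k$ equals $a_ka_j^{-1}$ in
$G_\Theta$, so labels of cycles are trivial. Conversely, in the group presented
by the cycles, the label of a path from $i_0$ to $j$ depends only on $j$. If we
call it $a_j$, then $a_{i_0}=1$ and (\ref{prog}) holds. The two substitutions
are mutually inverse.

Given signs $\epsilon_i$, leave each vertex $i$ towards $\sigma(i)$ if
$\epsilon_i=1$ and towards $\tau(i)$ if $\epsilon_i=-1$. This step has label
$x_i^{\epsilon_i}$. Since $I$ is finite, repeated steps run into an embedded
cycle, and its label blocks the given signs.

(b) Let $f$ be such a homomorphism, let $c$ be an extreme element of
$\{f(a_i)\mid i\in I\}$, and let $J=\{i\mid f(a_i)=c\}$. For $i\in J$ both
$f(x_i)c$ and $f(x_i)^{-1}c$ belong to this set, by (\ref{prog}). Hence
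$f(x_i)=1$, and so $\sigma(i),\tau(i)\in J$. Thus $J$ is a nonempty finite set
invariant under $\sigma$ and $\tau$. As $\Theta$ is connected, $J=I$, and $f$
kills every $x_i$.
\end{proof}

We turn to unique products. Our reference for CAT$(-1)$ spaces is \cite{B-H}.
The translation length of an isometry $g$ is $\ell(g)=\inf_x d(x,gx)$, and $g$
is hyperbolic if this infimum is positive and attained. In that case
$\ell(g^k)=k\ell(g)$ for $k\geq1$. We write
$$S(x,y)=\sinh\frac{d(x,y)}2,\qquad\mbox{so that}\qquad
\cosh d(x,y)=1+2S(x,y)^2 .$$
Parts (i) and (ii) of the next lemma are standard comparison estimates. Part
(iii) is a quantitative form of Bowditch's estimate. We derive it from the
Ptolemy inequality, whose role in CAT$(-1)$ geometry is discussed in \cite{F-S}.

\begin{lemma}\label{ineq}
Let $X$ be a proper \textup{CAT}$(-1)$ space.
\begin{enumerate}
\item[(i)] If $m$ is the midpoint of a segment $[p,q]$ of length $2\rho$, and
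$x$ is within distance $R$ of both $p$ and $q$, then
$\cosh d(x,m)\leq\cosh R/\cosh\rho$.
\item[(ii)] Let ${\cal A}\subset X$ be finite and nonempty, and let $o$ and $R$
be the center and radius of a smallest closed ball containing it. For every
$y\in X$ there is $x\in{\cal A}$ with $\cosh d(x,y)\geq\cosh R\,\cosh d(o,y)$.
\item[(iii)] If $g$ is a hyperbolic isometry, then for all $x,y\in X$
$$S(x,gy)+S(x,g^{-1}y)\ \geq\ 2\sinh\frac{\ell(g)}2\cdot S(x,y).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_t$, $0\leq t\leq T$, be a unit speed geodesic. For every $x$,
\begin{equation}\label{stewart}
\sinh T\,\cosh d(x,z_t)\leq
\sinh(T-t)\cosh d(x,z_0)+\sinh t\,\cosh d(x,z_T).
\end{equation}
Indeed, equality holds in the hyperbolic plane, and the inequality follows by
comparison. Taking $t=T/2$ gives (i).

For (ii) we may assume that $T=d(o,y)>0$. The function
$F(z)=\max_{x\in{\cal A}}\cosh d(x,z)$ attains its minimum $\cosh R$ at $o$.
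Applying (\ref{stewart}) to the geodesic from $o$ to $y$, we get
$$F(o)\sinh T\leq F(z_t)\sinh T\leq F(o)\sinh(T-t)+F(y)\sinh t .$$
The outer terms agree at $t=0$. Comparing their derivatives there gives
$F(y)\geq F(o)\cosh T$.

For (iii) we use the fact that any four points satisfy
\begin{equation}\label{ptolemy}
S(p,q)S(p',q')\leq S(p,p')S(q,q')+S(p,q')S(q,p').
\end{equation}
In the upper half-plane $S(z,w)=|z-w|/(2\sqrt{{\rm Im}\,z\ {\rm Im}\,w})$, so
there (\ref{ptolemy}) is the Euclidean Ptolemy inequality. In general, there are
four points of the hyperbolic plane for which the distances on the right are
unchanged and those on the left are no smaller \cite[II.1.11]{B-H}. This proves
(\ref{ptolemy}).

Put $S_k=S(y,g^ky)$ and $\lambda=S_2/S_1>0$. Apply (\ref{ptolemy}) to
$(p,q,p',q')=(x,y,gy,g^{-1}y)$ and to $(y,g^{k+1}y,gy,g^2y)$, and divide by
$S_1$. The results are
$$\lambda S(x,y)\leq S(x,gy)+S(x,g^{-1}y),\qquad
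S_{k+1}\leq S_{k-1}+\lambda S_k\quad(k\geq1).$$
Let $\mu>1$ satisfy $\mu-\mu^{-1}=\lambda$. By induction the second inequality
gives $S_k\leq S_1\mu^{k-1}$. Since $S_k\geq\sinh(k\ell(g)/2)$ for all $k$, we
have $\mu\geq e^{\ell(g)/2}$. Hence $\lambda\geq2\sinh(\ell(g)/2)$, and the
first inequality yields (iii).
\end{proof}

The factor in (iii) equals $2$ when $\ell(g)=2\log(1+\sqrt2)$, that is, when
$\cosh\ell(g)=3$. We shall allow translation lengths a little below this value,
provided that the short elements are kept apart.

\begin{definition}\label{sparse}
An action of a group $G$ by isometries of a proper \textup{CAT}$(-1)$ space $X$
is \textup{sparse} if
\begin{enumerate}
\item[(A)] every $g\neq1$ is hyperbolic, with $\cosh\ell(g)\geq2.99$, and
\item[(B)] for every $o\in X$, at most two elements $g\neq1$ satisfy
$\cosh d(o,go)<3.03$.
\end{enumerate}
\end{definition}

\begin{lemma}[Main Lemma]\label{main}
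A group that has a sparse action has the unique product property.
\end{lemma}

\begin{proof}
By (A) the action is free and $G$ is torsion free. Suppose that nonempty finite
sets $A,B\subset G$ have no unique product. Fix a point $z\in X$ and put
${\cal A}=A^{-1}z$ and ${\cal B}=Bz$. Call $g\neq1$ a \emph{shift} of a pair
$(x,y)\in{\cal A}\times{\cal B}$ if $(gx,gy)\in{\cal A}\times{\cal B}$. If
$ab=a'b'$ with $(a,b)\neq(a',b')$, then $a'^{-1}a=b'b^{-1}$ is a shift of
$(a^{-1}z,bz)$. Thus every pair has a shift.

Let $o$ and $R$ be the center and radius of a smallest closed ball containing
${\cal A}$, and put
$$R'=\max_{y\in{\cal B}}d(o,y),\qquad M=\cosh R\,\cosh R',\qquad
D=\max_{{\cal A}\times{\cal B}}d(x,y).$$
By Lemma \ref{ineq}(ii),
\begin{equation}\label{DM}
\cosh D\geq M .
\end{equation}

We first show that the shifts of all long pairs move the one point $o$ by
little. More precisely, if $g$ is a shift of $(x,y)$ and $\kappa>0$, then
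\begin{equation}\label{shift}
\cosh d(x,y)\geq\kappa M\quad\Longrightarrow\quad
\cosh d(o,go)<\frac4\kappa-1 .
\end{equation}
Let $2\rho=d(o,go)$ and let $m$ be the midpoint of $[o,g^{-1}o]$. The point $x$
is within $R$ of both ends of this segment, and $y$ is within $R'$ of both ends.
Lemma \ref{ineq}(i) and the inequality $\cosh(s+t)<2\cosh s\cosh t$ give
$$\kappa M\leq\cosh d(x,y)<2\cosh d(x,m)\cosh d(y,m)\leq\frac{2M}{\cosh^2\rho}.$$
Since $\cosh2\rho=2\cosh^2\rho-1$, this proves (\ref{shift}).

Now choose a pair $(x,y)$ with $d(x,y)=D$, and a shift $g$ of it. By (\ref{DM})
and (\ref{shift}),
\begin{equation}\label{three}
\cosh d(o,go)<3 .
\end{equation}
The pairs $(x,gy)$ and $(gx,y)$ also lie in ${\cal A}\times{\cal B}$. Condition
(A) gives $\sinh^2(\ell(g)/2)\geq0.995$, so by Lemma \ref{ineq}(iii) one of
$S(x,gy)^2$ and $S(gx,y)^2$ is at least $0.995\,S(x,y)^2$. Replacing $(x,y,g)$
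by $(gx,gy,g^{-1})$ interchanges the two, so we may assume that it is the first.
Then
$$\cosh d(x,gy)\geq0.995\cosh D\geq0.995\,M .$$
Let $h$ be a shift of $(x,gy)$. By (\ref{shift}),
$\cosh d(o,ho)<4/0.995-1<3.03$. The distinct elements $g$ and $g^{-1}$ satisfy
the same bound, so (B) forces $h=g$ or $h=g^{-1}$.

Suppose that $h=g$. Then $gx\in{\cal A}$ and $y,g^2y\in{\cal B}$. Let $m'$ be
the midpoint of $[o,g^{-2}o]$, a segment of length at least $2\ell(g)$. The
point $y$ is within $R'$ of both its ends, and $g^{-1}o$ is at distance
$d(o,go)$ from both. By Lemma \ref{ineq}(i), (A) and (\ref{three}),
$$\cosh d(y,m')\leq\frac{\cosh R'}{2.99},\qquad
\cosh d(g^{-1}o,m')<\frac3{2.99}<\cosh0.1 .$$
Since $d(x,g^{-1}o)\leq R$, we obtain $d(x,m')<R+0.1$. Therefore
$$\cosh D<2\cosh d(x,m')\cosh d(y,m')\leq\frac{2e^{0.1}}{2.99}\,M<M,$$
contrary to (\ref{DM}).

Suppose that $h=g^{-1}$. The pair $(x',y')=(gx,gy)$ has $d(x',y')=D$, and now
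$hy'\in{\cal B}$ and $x',h^2x'\in{\cal A}$. The estimates of the last paragraph
apply to this pair and to $h$, with the roles of $({\cal A},R)$ and
$({\cal B},R')$ exchanged. They again give $\cosh D<M$, a contradiction.
\end{proof}

It remains to find a sparse action of $G_\Theta$. Let $K$ be the 2-complex with
two vertices $v$ and $w$, an edge $a_i$ from $v$ to $w$ for each $i\in I$, and a
square $Q_i$ attached along $a_{\sigma(i)}a_i^{-1}a_{\tau(i)}a_i^{-1}$ for each
$i\in I$. Collapsing $a_{i_0}$ shows that $\pi_1(K)=G_\Theta$. At each of $v$
and $w$, the square $Q_i$ has one corner between $a_i$ and $a_{\sigma(i)}$ and
one between $a_i$ and $a_{\tau(i)}$. Hence both vertex links are copies of
$\Theta$.

Let $\gamma\geq72$ be the girth of $\Theta$. We make each $Q_i$ a regular square
of the hyperbolic plane, with angles $\theta=2\pi/\gamma\leq\pi/36$. Every
embedded cycle in a link then has length at least $2\pi$. By the link condition
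and the Cartan--Hadamard theorem \cite[II.5.2, II.5.6, II.4.1]{B-H}, the
universal cover $X$ of $K$ is a proper CAT$(-1)$ space. The group $G_\Theta$
acts on it freely, properly and cocompactly, so its nontrivial elements are
hyperbolic isometries \cite[II.6.10]{B-H}.

We need three measurements of the square. Let $L$ be its side length, and let
$2r$ be the length of the common perpendicular of two opposite sides, which
joins their midpoints. Let $\eta$ be the distance from the midpoint of a side to
the line containing an adjacent side. The trigonometry of right triangles gives
$$\cosh r=\sqrt2\cos\frac\theta2,\qquad
\cosh\frac L2=\frac1{\sqrt2\,\sin(\theta/2)},\qquad
\sinh\eta=\sin\theta\,\sinh\frac L2 .$$
Thus $\cosh2r=1+2\cos\theta$ and $\sinh^2\eta=\cos\theta\,(1+\cos\theta)$. Since
$\cos\theta>0.995$,
\begin{equation}\label{numbers}
2.99<\cosh2r<3,\qquad 1.75<2r<1.77,\qquad \eta>1.1 .
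\end{equation}
A geodesic of $X$ that starts at the midpoint of an edge stays in one square
until it reaches another side of that square. Hence \emph{the midpoint of an
edge is at distance more than $1.1$ from every other edge.}

If its squares are made Euclidean, $X$ becomes a CAT$(0)$ square complex. We may
therefore use the following combinatorial facts about such complexes
\cite{Sa,H-W}. The closed cells are embedded. The squares crossed by a
hyperplane form a subcomplex $T\times[0,1]$, where $T$ is a tree. Removing
$T\times(0,1)$ leaves two components, one containing $T\times\{0\}$ and the
other $T\times\{1\}$. Any two disjoint closed cells lie in different components
for some hyperplane. All distances below refer to the CAT$(-1)$ metric.

\begin{lemma}\label{cross}
A geodesic of length less than $2.2$ joining two disjoint closed cells of $X$
contains a segment that lies in one square and joins interior points of two
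opposite sides. In particular, disjoint closed cells are at distance at least
$2r$.
\end{lemma}

\begin{proof}
Take a hyperplane separating the two cells. The geodesic contains a segment
$\beta$ running in $T\times[0,1]$ from $T\times\{0\}$ to $T\times\{1\}$. Call
the closed edges crossed by the hyperplane \emph{rungs}. If $\beta$ meets no
rung, it is a segment of the required kind.

Suppose that $\beta$ meets a rung, at distances $t$ and $L-t$ from its ends.
Since $T$ is bipartite, we can fold $T\times[0,1]$ onto one of its squares,
isometrically on each square and preserving the second coordinate. The folded
path has the same length as $\beta$. This length is at least
$\varphi(t)+\varphi(L-t)$, where $\varphi(t)$ is the distance from the point of
a side at distance $t$ from a corner to the line containing the other side at
that corner. The distance to a line is a convex function, so this sum is at
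least $2\varphi(L/2)=2\eta>2.2$. This contradicts the assumption on the length.
\end{proof}

\begin{lemma}\label{action}
The action of $G_\Theta$ on $X$ is sparse, and $\ell(g)\geq2r$ for all $g\neq1$.
\end{lemma}

\begin{proof}
Let $Q$ be a square of $X$ lying over $Q_i$. Two opposite sides of $Q$ lie over
$a_i$. Let $g_Q$ be the element of $G_\Theta$ taking one of them to the other.
It takes one corner of $Q$ over $v$ to the other such corner, and likewise over
$w$. We note that
\begin{equation}\label{meet}
g\neq1\ \mbox{ and }\ Q\cap gQ\neq\emptyset\quad\Longrightarrow\quad
g=g_Q^{\pm1}.
\end{equation}
Indeed, the intersection contains a vertex $u$. Then $u$ and $g^{-1}u$ are
distinct corners of $Q$ over the same vertex of $K$, and (\ref{meet}) follows
because the action is free.

The common perpendicular of the two sides over $a_i$ projects to a closed curve
in $K$. This curve crosses $a_i$ at its midpoint, at right angles, so it is a
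local geodesic. It lifts to an axis of $g_Q$, and hence $\ell(g_Q)=2r$. If
$g\neq1$ is not of the form $g_Q^{\pm1}$, then by (\ref{meet}) and Lemma
\ref{cross} it moves every point by at least $2r$. With (\ref{numbers}), this
proves (A).

To prove (B), fix $o\in X$ and let $g\neq1$ satisfy $\cosh d(o,go)<3.03$. Then
$d(o,go)<1.78$. Also $\cosh2r>2.99$ and $\sinh2r>2.8$, so the mean value theorem
gives
\begin{equation}\label{slack}
d(o,go)<2r+0.015 .
\end{equation}

\emph{Case 1: $o$ is within $0.2$ of the midpoint $m$ of an edge $e$.} Then
$d(m,gm)<2.2$. The edges $e$ and $ge$ are disjoint, because the ends of $e$ lie
in different orbits and $g$ fixes neither. By Lemma \ref{cross}, the geodesic
from $m$ to $gm$ crosses a square from an interior point $p$ of one side to an
interior point $q$ of the opposite side. Since
$$d(m,p)+d(q,gm)<2.2-2r<1.1,$$
these two sides are $e$ and $ge$. They lie over the same edge $a_i$ of $K$. As
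$\sigma(k)\neq\tau(k)$ for all $k$, they must be the two sides over $a_i$ of a
square over $Q_i$. There are exactly two squares over $Q_i$ containing $e$. So
there are at most two possibilities for $ge$, and hence for $g$.

\emph{Case 2: $o$ is not within $0.2$ of the midpoint of any edge.} Fix a square
$Q$ containing $o$. By (\ref{meet}) it suffices to show that $Q$ meets $gQ$.
Suppose that it does not. By Lemma \ref{cross}, the geodesic from $o$ to $go$
crosses some square from a point $p$ of one side to the opposite side. By
(\ref{slack}), $d(o,p)<0.015$. Let $t$ be the distance from $p$ to the midpoint
of its side. In the hyperbolic plane, the distance $\delta$ from $p$ to the line
containing the opposite side satisfies $\sinh\delta=\cosh t\,\sinh2r$. Since
$\delta\leq d(o,go)$,
$$\cosh^2t<\frac{3.03^2-1}{2.99^2-1}<1.031 .$$
Hence $t\leq\sinh t<0.18$. Thus $o$ is within $0.195$ of the midpoint of an
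edge, which is excluded in this case.
\end{proof}

Theorem \ref{thm} now follows. The group $G_\Theta$ acts freely, properly and
cocompactly on a CAT$(-1)$ space, so it is torsion free and hyperbolic. It is
infinite because $\ell(g_Q)>0$. Part (a) is a consequence of Lemma \ref{action}
and the Main Lemma, and part (b) of Proposition \ref{complete}(b).

The theorem has consequences for group rings, for subgroups of finite index, and
for Bowditch's bound.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] For every field $k$, the ring $k[G_\Theta]$ has no zero divisors and
only trivial units, although $G_\Theta$ has no locally invariant order.
\item[(ii)] The finitely generated group $G_\Theta\wr{\mathbb Z}$ has the unique
product property, and none of its subgroups of finite index is diffuse.
\item[(iii)] Suppose that a group acts on a proper \textup{CAT}$(-1)$ space so
that every $g\neq1$ is hyperbolic with $\ell(g)>2\log(1+\sqrt2)$. Then the group
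is diffuse. This is false for every smaller constant.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The statements about the ring hold for all unique product groups
\cite{Pa,St}, and a group with a locally invariant order is diffuse \cite{L-M}.

(ii) The unique product property passes to extensions and to directed unions
\cite[Chapter 13]{Pa}, so the wreath product has it. Diffuseness passes to
subgroups, so it is enough to find a copy of $G_\Theta$ in each normal subgroup
$N$ of finite index $n$. Write $g_{(j)}$ for the copy of $g\in G_\Theta$ in the
$j$-th coordinate. The $n$-th power of the generator of ${\mathbb Z}$ lies in
$N$, so $g_{(j+n)}\equiv g_{(j)}$ modulo $N$. Hence
$g_{(n)}g_{(2n)}\cdots g_{(n^2)}\equiv g_{(0)}^n\equiv1$, and
$g\mapsto g_{(n)}g_{(2n)}\cdots g_{(n^2)}$ embeds $G_\Theta$ in $N$.

(iii) The first assertion follows by Bowditch's argument. Let $C$ be a finite
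subset of the group with at least two elements. Fix a point $z$, and choose
$c\in C$ maximizing $S(z,cz)$; this maximum is positive. For $g\neq1$, Lemma
\ref{ineq}(iii) gives $S(z,gcz)+S(z,g^{-1}cz)>2S(z,cz)$, so $c$ is extreme. On
the other hand, all nontrivial elements of the non-diffuse group $G_\Theta$
satisfy $\cosh\ell(g)\geq1+2\cos(2\pi/\gamma)$, by Lemma \ref{action}. This
bound tends to $3$ as the girth $\gamma$ tends to infinity.
\end{proof}

In contrast with (ii), the group $G_\Theta$ itself does have a diffuse subgroup
of finite index. It is hyperbolic and acts properly and cocompactly on a
CAT$(0)$ square complex. By Agol's theorem \cite{Ag}, together with \cite{H-W},
it therefore has a subgroup of finite index that embeds in a right-angled Artin
group, and such a subgroup is left-orderable.

Our argument relies on negative curvature and on large girth, and it leaves the
following questions open.

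\begin{problem}
\begin{enumerate}
\item[(i)] Is every amenable group with unique products diffuse? By \cite{L-M}
it would then be left-orderable.
\item[(ii)] Is there a 3-manifold group that has unique products and is not
diffuse? What happens for the Weeks manifold, and for the hyperbolic double
branched covers of alternating links?
\item[(iii)] What is the least number that can replace $72$ in Theorem
\ref{thm}?
\item[(iv)] Is the constant in Corollary \ref{cor}(iii) also optimal among
closed real hyperbolic manifolds of arbitrary dimension?
\end{enumerate}
\end{problem}

\begin{thebibliography}{DPT}

\bibitem[Ag]{Ag} I.~Agol, The virtual Haken conjecture (with an appendix by
I.~Agol, D.~Groves and J.~Manning), {\it Doc. Math.} 18 (2013), 1045--1087.

\bibitem[Bo]{Bo} B.~H.~Bowditch, A variation on the unique product property,
{\it J. London Math. Soc.} (2) 62 (2000), 813--826.

\bibitem[B-H]{B-H} M.~R.~Bridson, A.~Haefliger, {\it Metric spaces of
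non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[Ch]{Ch} I.~M.~Chiswell, Locally invariant orders on groups,
{\it Internat. J. Algebra Comput.} 16 (2006), 1161--1179.

\bibitem[DPT]{DPT} M.~K.~D\c{a}bkowski, J.~H.~Przytycki, A.~A.~Togha,
Non-left-orderable 3-manifold groups, {\it Canad. Math. Bull.} 48 (2005),
32--40.

\bibitem[De]{De} T.~Delzant, Sur l'anneau d'un groupe hyperbolique,
{\it C. R. Acad. Sci. Paris S\'er. I Math.} 324 (1997), 381--384.

\bibitem[F-S]{F-S} T.~Foertsch, V.~Schroeder, Hyperbolicity, CAT$(-1)$-spaces
and the Ptolemy inequality, {\it Math. Ann.} 350 (2011), 339--356.

\bibitem[Ga]{Ga} G.~Gardam, A counterexample to the unit conjecture for group
rings, {\it Ann. of Math.} (2) 194 (2021), 967--979.

\bibitem[Gr]{Gr} J.~E.~Greene, Alternating links and left-orderability,
{\it Proc. Amer. Math. Soc.} 146 (2018), 2707--2709.

\bibitem[H-W]{H-W} F.~Haglund, D.~T.~Wise, Special cube complexes,
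{\it Geom. Funct. Anal.} 17 (2008), 1551--1620.

\bibitem[K-R]{K-R} S.~Kionke, J.~Raimbault, On geometric aspects of diffuse
groups (with an appendix by N.~Dunfield), {\it Doc. Math.} 21 (2016), 873--915.

\bibitem[L-M]{L-M} P.~Linnell, D.~Witte Morris, Amenable groups with a locally
invariant order are locally indicable, {\it Groups Geom. Dyn.} 8 (2014),
467--478.

\bibitem[Pa]{Pa} D.~S.~Passman, {\it The algebraic structure of group rings},
Wiley, 1977.

\bibitem[Pr]{Pr} S.~D.~Promislow, A simple example of a torsion-free, non unique
product group, {\it Bull. London Math. Soc.} 20 (1988), 302--304.

\bibitem[R-S]{R-S} E.~Rips, Y.~Segev, Torsion-free group without unique product
property, {\it J. Algebra} 108 (1987), 116--126.

\bibitem[Sa]{Sa} M.~Sageev, Ends of group pairs and non-positively curved cube
complexes, {\it Proc. London Math. Soc.} (3) 71 (1995), 585--617.

\bibitem[St]{St} A.~Strojnowski, A note on u.p. groups, {\it Comm. Algebra} 8
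(1980), 231--234.

\bibitem[Wa]{Wa} M.~Wada, Group invariants of links, {\it Topology} 31 (1992),
399--406.

\end{thebibliography}

\end{document}
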